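\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[width=17cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sI}{\mathscr I}
\newcommand{\sJ}{\mathscr J}
\newcommand{\sD}{\mathsf D}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

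\begin{document}

\title{Generalized K\"ahler geometry and noncommutative coordinate rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that generalized K\"ahler geometry of symplectic type is the semiclassical limit of associative multiplication. Consider a composable sequence of prequantized generalized K\"ahler structures on a compact manifold, with positive composites and with $H^2(\cO)=0$. At each large level $k$ we construct Hilbert spaces of the Riemann--Roch dimension which quantize all the composites, together with surjective products which are associative to all orders in $1/k$ and from which the geometry can be recovered. This realizes asymptotically, for arbitrary holomorphic Poisson structures, the noncommutative homogeneous coordinate ring proposed by Gualtieri and previously constructed in the presence of torus symmetry. Conversely, we prove that associativity of products of this kind forces the equations of generalized K\"ahler geometry, including the integrability of both complex structures. The two main tools are a quantization of Morita equivalence along a brane and a spectral gap for a chain of Toeplitz operators.
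\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The quantization of a compact K\"ahler manifold is more than a sequence of Hilbert spaces. If $L$ is a prequantum line bundle, then sections of its powers can be multiplied. The resulting commutative ring determines the complex manifold, and its inner products determine the metric in the limit of large degree. This is the basic link between K\"ahler geometry and projective geometry.

Generalized K\"ahler geometry is expected to stand in the same relation to \emph{noncommutative} projective geometry. Bischoff, Gualtieri and Zabzine \cite{BGZ} showed that a generalized K\"ahler structure of symplectic type is a morphism between two holomorphic Poisson manifolds, namely a Morita equivalence with a brane bisection, and that these morphisms compose; see \cite{AGJ} for structures of arbitrary type. According to a proposal of Gualtieri \cite{G10}, which is close to brane quantization \cite{GW}, each morphism should have a finite-dimensional quantization, and composition should become a product. A composable sequence would then give a homogeneous coordinate ring, or more precisely a $\mathbb Z$-algebra \cite{BP}, for a noncommutative variety.

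The difficulty is that the symplectic form is not of type $(1,1)$ for either complex structure, so there are no holomorphic sections to multiply. To our knowledge the proposal has been carried out only in the presence of torus symmetry. For tori, see \cite{AZ} and the recent work \cite{ACHRW}. For toric varieties with invariant Poisson structure it was achieved by Bischoff and Gualtieri \cite{BG}, using a multiplicative polarization of the symplectic groupoid. Formal quantization \cite{K} applies to all Poisson structures, but it keeps the degree fixed as $\hbar\to0$, whereas generalized K\"ahler geometry appears when the degree is of order $1/\hbar$.

In this paper we construct the spaces and the products in this regime, without assuming any symmetry, any polarization, or the integrability of the Poisson structure to a groupoid. We also prove a converse, which derives the generalized K\"ahler equations from associativity. Three limitations should be stated at once. Our products are associative up to an error $O(k^{-\infty})$, and we do not prove that they can be corrected to be exactly associative at a fixed level $k$, as they are in \cite{BG}. The construction assumes $H^2(\cO)=0$, which holds for instance on every Fano manifold. Finally, positivity of the composites is a hypothesis. On a K\"ahler manifold with $H^2(\cO)=0$ it can be arranged for small multiples of any Poisson structure, and we do not address large ones.

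The paper is organized as follows. In Section~\ref{chains} we show that a positive chain of generalized K\"ahler structures equips the diagonal of $M\times\dots\times M$ with a positive Levi form. In Section~\ref{kahler} we use the K\"ahler case to explain why this should lead to a product, and we recall the Toeplitz calculus.

In Section~\ref{morita} we embed quantizations of the two holomorphic Poisson structures in the Toeplitz star algebra as commuting subalgebras. The obstruction argument resembles the one used to quantize integrable systems \cite{GvS}. This allows us to define the tensor product of two Hilbert spaces over the quantized structure sheaf.

Section~\ref{ground} computes such tensor products as spaces of ground states. Theorem~\ref{gs} is a semiclassical relative of the construction of Toeplitz structures by Boutet de Monvel and Guillemin \cite{BdMG}. We give a direct proof, combining an inequality familiar from quantum spin chains \cite{FNW} with Witten's localization \cite{W}.

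In Section~\ref{ring} we prove the main result, Theorem~\ref{main}, and apply it to projective Poisson manifolds. The converse, Theorem~\ref{converse}, is proved in Section~\ref{conv}.

\section{Chains of generalized K\"ahler structures}\label{chains}

Throughout, $M$ is a compact connected manifold of dimension $2n$. As in \cite{BGZ}, we regard 2-forms and bivectors as maps between $TM$ and $T^*M$. A \emph{degenerate generalized K\"ahler structure of symplectic type} is a quadruple $(I_+,I_-,Q,F)$. Here $I_\pm$ are complex structures, $Q$ is a real bivector for which $\sigma_\pm=-\frac14(I_\pm Q+\ii Q)$ is a holomorphic Poisson structure on $X_\pm=(M,I_\pm)$, and $F$ is a closed real 2-form satisfying
\begin{equation}\label{gk}
I_+-I_-=QF,\qquad FI_++I_-^*F=0.
\end{equation}
The second equation gives $F(v,I_+v)=F(v,I_-v)$. We call $F$ \emph{positive} if this quadratic form is a Riemannian metric. Up to $B$-field transformations, the positive quadruples are exactly the generalized K\"ahler (GK) structures of symplectic type \cite{G10}.

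For a symplectic form $F$ we write $\pi(\xi,\zeta)=\zeta(F^{-1}\xi)$, $X_f=F^{-1}df$ and $\{f,g\}=X_f(g)$. The next lemma is the restriction to the brane of the dual pair property of the Morita equivalence in \cite{BGZ}.

\begin{lemma}\label{brackets}
Let $(I_+,I_-,Q,F)$ be a GK structure.
\begin{enumerate}
\item The map $F^{-1}$ identifies $T^*_{1,0}X_\pm$ with $T^{0,1}X_\mp$. Hence the sheaves $\cO_\pm$ of holomorphic functions are each other's Poisson commutants.
\item On $T^*_{1,0}X_\pm$ we have $\pi=\pm\sigma_\pm$.
\item If $0\ne\xi\in T^*_{1,0}X_\pm$, then $-\ii\pi(\xi,\bar\xi)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The second equation in \eqref{gk} and its transpose give $I_\pm F^{-1}=-F^{-1}I_\mp^*$, which proves (1). The first equation then reads $Q=\pm(I_\pm F^{-1}+F^{-1}I_\pm^*)$. On $T^*_{1,0}X_\pm$ this gives $Q=\pm2\ii\pi$, while $\sigma_\pm=-\frac\ii2Q$. This proves (2). Finally, $F^{-1}\xi=w+\ii I_\mp w$ for a real vector $w$, and $\pi(\xi,\bar\xi)=2\ii F(w,I_\mp w)$.
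\end{proof}

Solutions of \eqref{gk} with the same $Q$ are composed by adding their 2-forms, and the inverse of $(I_+,I_-,Q,F)$ is $(I_-,I_+,Q,-F)$; see \cite[Section 6]{BGZ}.

\begin{definition}
A \emph{chain} of length $N$ is a sequence of degenerate GK structures $(I_{l-1},I_l,Q,F_l)$, for $1\le l\le N$. We write $(X_l,\sigma_l)$ for its holomorphic Poisson manifolds, and $F_{ij}=F_{i+1}+\dots+F_j$ for the composite relating $X_i$ and $X_j$. The chain is \emph{positive} if every $F_{ij}$ with $i<j$ is positive.
\end{definition}

\begin{example}\label{hitchin}
Let $(M,I,\sigma)$ be a holomorphic Poisson manifold with $H^2(\cO)=0$, and let $\omega$ be a K\"ahler form. By the work of Hitchin, Goto and Gualtieri \cite{H,Go,G18}, also recalled in \cite[Section 2]{APS}, there is a smooth family of degenerate GK structures $(I,I-QG_t,Q,G_t)$ for small real $t$, with
\[
G_0=0,\qquad \dot G_0=\omega,\qquad [G_t]=t[\omega].
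\]
For $t<t'$ in a small interval $[-t_0,t_0]$, the form $(G_{t'}-G_t)/(t'-t)$ is close to $\omega$ and therefore positive. Any increasing sequence of times in this interval thus gives a positive chain.
\end{example}

Given a positive chain of length $r$, equip $M^r$ with the symplectic form $\Omega=F_1\oplus\dots\oplus F_r$ and the corresponding bivector $\pi_\Omega$. The form $\Omega$ restricts to $F_{0r}$ on the diagonal $\Delta\cong M$. Write $\xi_{(l)}$ for a covector $\xi$ placed in the $l$-th factor. The complexified conormal bundle of $\Delta$ is $\cN\oplus\bar\cN$, where
\[
\cN=\operatorname{span}\{\xi_{(l)}-\xi_{(l+1)}\ :\ \xi\in T^*_{1,0}X_l,\ 0<l<r\}.
\]
Parts (1) and (2) of Lemma~\ref{brackets} say that $\cN$ is isotropic for $\pi_\Omega$.

\begin{lemma}\label{levi}
The Levi form $-\ii\pi_\Omega(\nu,\bar\nu)$ is positive definite on $\cN$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=1$ being empty. Let $\cN'\subset\cN$ be the bundle associated to the first $r-1$ factors, and let $\xi\in T^*_{1,0}X_{r-1}$. By Lemma~\ref{brackets}(1), $\xi_{(r-1)}$ is $\pi_\Omega$-orthogonal to $\cN'$. By the inductive hypothesis there is a unique $\hat\xi\in\xi_{(r-1)}+\cN'$ which is also orthogonal to $\bar\cN'$.

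The vector $v=\Omega^{-1}\hat\xi$ is then tangent to the diagonal of $M^{r-1}$, and restriction to that diagonal gives $F_{0,r-1}v=\xi$. The covectors $\hat\xi-\xi_{(r)}$ span the Levi-orthogonal complement of $\cN'$ in $\cN$. On them the Levi form equals
\[
-\ii\,\bar\xi(F_{0,r-1}^{-1}\xi)-\ii\,\bar\xi(F_r^{-1}\xi),
\]
which is positive for $\xi\neq0$ by Lemma~\ref{brackets}(3).
\end{proof}

\section{Motivation: products in the K\"ahler case}\label{kahler}

Let $L_1$ and $L_2$ be positive holomorphic line bundles on $X$. The product
\[
H^0(X,L_1^k)\otimes H^0(X,L_2^k)\longrightarrow H^0(X,L_1^k\otimes L_2^k)
\]
is restriction to the diagonal of $X\times X$. It is surjective for large $k$, so its target may be identified with the orthogonal complement of its kernel; see \cite{F} for the asymptotics of the resulting norm. The ideal of the diagonal is generated locally by the differences $f(x)-f(y)$ with $f$ holomorphic. Informally, then, the target is the common kernel of the adjoints of the operators $f\otimes1-1\otimes f$. It is a tensor product over $\cO$.

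This description does not mention holomorphic sections. It needs only Hilbert spaces on which holomorphic functions act locally, and these exist on any prequantized symplectic manifold. For a GK structure the operators attached to holomorphic functions no longer commute. However, Lemma~\ref{brackets} indicates that $\cO_+$ should act on the left and $\cO_-$ on the right, so that a tensor product can still be formed.

\subsection{Toeplitz operators}

Let $(Y,\Omega)$ be a compact symplectic manifold, \emph{prequantized} by a Hermitian line bundle $L$ with a unitary connection of curvature $-\ii\Omega$. Choose a compatible almost complex structure. Let $\cH$ be the kernel of the spin$^c$ Dirac operator twisted by $L^k$, and for a smooth scalar or matrix function $f$ let $T_f$ be the compression to $\cH$ of multiplication by $f$. We suppress the level $k$, which is always taken to be large. Error terms refer to the operator norm, and $A\equiv B$ means $A-B=O(k^{-\infty})$.

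We have $T_1=1$, $T_f^*=T_{\bar f}$, and $T_f\ge0$ when $f\ge0$. We use two results of Ma and Marinescu.
\begin{itemize}
\item \cite{MM08} The norm $\|T_f\|$ tends to $\sup|f|$. There are bidifferential operators $C_m$ such that $T_fT_g\sim\sum k^{-m}T_{C_m(f,g)}$, with $C_0(f,g)=fg$ and $C_1(f,g)-C_1(g,f)=\ii\{f,g\}$.
\item \cite{MM02} After twisting by any fixed Hermitian bundle with connection, the Dirac operator has no odd kernel, and its nonzero eigenvalues have modulus at least $c\sqrt k$.
\end{itemize}
The $C_m$ define a sheaf of algebras $\sC=(C^\infty_Y[[\hbar]],\star)$, on which complex conjugation is an anti-involution. We call the leading term $u_0$ of $u=\sum\hbar^mu_m$ its \emph{symbol}. For a global section $u$, we let $T_u$ be a sequence of operators asymptotic to $\sum k^{-m}T_{u_m}$, so that $T_uT_v\equiv T_{u\star v}$. On a product of manifolds, $\cH$, $T$ and $\star$ are the tensor products of those of the factors.

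\begin{lemma}\label{rank}
Let $p$ be a smooth family of orthogonal projections of $\CC^R$, with image the vector bundle $W$. The spectral projection of $T_p$ for $[\frac12,1]$ equals $T_p+O(k^{-1})$, and has rank $\int_Y\operatorname{ch}(W)e^{k\Omega/2\pi}\Td(Y)$.
\end{lemma}

\begin{proof}
The first claim holds because $T_p^2=T_p+O(k^{-1})$. Twist the Dirac operator by $\CC^R$, using first the trivial connection and then the connection induced on $W\oplus W^\perp$. The two operators differ by $O(1)$, so the spectral gap shows that the projections onto their kernels differ by $O(k^{-1/2})$. Thus $T_p$ is within $O(k^{-1/2})$ of the projection onto the kernel of the Dirac operator twisted by $W$. The index theorem gives the dimension of that kernel.
\end{proof}

\section{Quantization of Morita equivalence}\label{morita}

A \emph{quantization} of a holomorphic Poisson manifold $(X,\sigma)$ is a sheaf $\sA$ of $\CC[[\hbar]]$-algebras with local isomorphisms to $(\cO[[\hbar]],*)$. Here $*$ is a bidifferential deformation of the product with $[f,g]=\ii\hbar\,\sigma(df,dg)+O(\hbar^2)$, and the transition maps are series of differential operators beginning with the identity.

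Every holomorphic Poisson structure has a quantization in a weaker sense, as an algebroid stack deforming the trivial one \cite{K,CDH,Y}. There the transition maps satisfy the cocycle condition up to conjugation by elements of $1+\hbar\sA$. At each order this defect is a class in $H^2(X,\cO)$. So a quantization in our sense exists whenever $H^2(X,\cO)=0$.

A $\CC[[\hbar]]$-linear map of sheaves $\sA\to C^\infty[[\hbar]]$ is \emph{differential} if, in each trivialization, its coefficients are finite sums $\sum c_\beta\partial^\beta$ of holomorphic derivatives with smooth coefficients $c_\beta$. Using a partition of unity, we can lift any such operator $\cO\to C^\infty$ to a differential map on $\sA$.

\begin{proposition}\label{embed}
Let $(I_+,I_-,Q,F)$ be a prequantized GK structure with $H^2(X_-,\cO)=0$, and let $\sA_+$ be a quantization of $(X_+,\sigma_+)$. There are a quantization $\sA_-$ of $(X_-,\sigma_-)$ and differential homomorphisms
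\[
\lambda:\sA_+\to\sC,\qquad \rho:\sA_-^{\mathrm{op}}\to\sC,
\]
which reduce modulo $\hbar$ to the inclusions of $\cO_\pm$, such that the image of $\rho$ is the commutant of the image of $\lambda$.
\end{proposition}

\begin{proof}
By Lemma~\ref{brackets}(1), the vector fields $X_f$ with $f\in\cO_+$ span $T^{0,1}X_-$. So a skew $p$-derivation $\gamma$ of $\cO_+$ with smooth values is the same as a $(0,p)$-form on $X_-$, through $\gamma(f_1,\dots,f_p)=\gamma(X_{f_1},\dots,X_{f_p})$. Since $[X_f,X_g]=X_{\{f,g\}}$, the Chevalley--Eilenberg differential becomes $\bar\partial_-$.

Step 1: construction of $\lambda$. Start with any differential lift of the inclusion, and suppose that
\[
\lambda(f)\star\lambda(g)-\lambda(fg)=\hbar^mR(f,g)+O(\hbar^{m+1}),\qquad m\ge1.
\]
By associativity, $R$ is a bidifferential Hochschild cocycle of $\cO_+$ with values in $C^\infty$. Hence $\gamma(f,g)=R(f,g)-R(g,f)$ is a biderivation. If $m=1$, then $\gamma=0$ by Lemma~\ref{brackets}(2). If $m\ge2$, the coefficient of $\hbar^{m+1}$ in the Jacobi identity for $\lambda(f),\lambda(g),\lambda(h)$ gives
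\[
\sum_{\mathrm{cyclic}}\Big(\{f,\gamma(g,h)\}+\gamma(f,\{g,h\})\Big)=0,
\]
that is, $\bar\partial_-\gamma=0$.

Let $v$ be a derivation of $\cO_+$ with smooth values, and add $\hbar^{m-1}$ times a lift of $v$ to $\lambda$. The defect remains $O(\hbar^m)$, and $\gamma$ changes by
\[
\ii\big(\{vf,g\}+\{f,vg\}-v\{f,g\}\big)=\ii\,\bar\partial_-v(f,g).
\]
Since $H^2(X_-,\cO)=0$, we can arrange that $\gamma=0$. By the Hochschild--Kostant--Rosenberg theorem, we then have locally $R(f,g)=u(fg)-fu(g)-u(f)g$ for a differential operator $u$. This equation is $C^\infty$-linear in $u$, so local solutions can be patched with a partition of unity. Adding a lift of $\hbar^mu$ to $\lambda$ removes $R$. The corrections converge $\hbar$-adically.

Step 2: the commutant. Work on a small polydisc in $X_-$. Suppose that $\rho:\cO_-[[\hbar]]\to\sC$ is a differential lift of the inclusion with
\[
[\lambda(f),\rho(u)]=\ii\hbar^{m+1}\gamma(f,u)+O(\hbar^{m+2}),\qquad m\ge1.
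\]
For $m=1$ the inclusion itself has this property. Since $\lambda$ is a homomorphism, $\gamma$ is a derivation in $f$. Therefore $\gamma(f,u)=\sum\gamma_\beta(X_f)\,\partial^\beta u$ for finitely many $(0,1)$-forms $\gamma_\beta$ on $X_-$. The Jacobi identity for $\lambda(f),\lambda(g),\rho(u)$, together with $X_f(\partial^\beta u)=0$, shows that each $\gamma_\beta$ is $\bar\partial_-$-closed. Write $\gamma_\beta=\bar\partial_-c_\beta$ and subtract $\hbar^m\sum c_\beta\partial^\beta$ from $\rho$. This removes $\gamma$, and in the limit $\rho$ takes values in the commutant.

Every section of the commutant has its symbol in $\cO_-$. By induction on the order, $\rho$ is therefore an isomorphism onto the commutant over the polydisc. In these trivializations the product and the transition maps are given by differential operators which take holomorphic values, and so have holomorphic coefficients. By Lemma~\ref{brackets}(2), the opposite of the commutant is a quantization of $\sigma_-$.
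\end{proof}

\subsection{The ideal of the diagonal}

Consider a positive prequantized chain with $H^2(X_l,\cO)=0$ for all $l$, and let $\cH_l$ and $\sC_l$ be the Hilbert space and star algebra of $F_l$. Choose a quantization $\sA_0$ of $X_0$ and apply Proposition~\ref{embed} repeatedly. We obtain quantizations $\sA_l$ of all the $X_l$, and homomorphisms with commuting images
\[
\lambda_l:\sA_{l-1}\to\sC_l,\qquad \rho_l:\sA_l^{\mathrm{op}}\to\sC_l.
\]
Fix $0<l<N$, and let $\sC$ be the star algebra of $(M\times M,F_l\oplus F_{l+1})$. For $f\in\sA_l(U)$, put
\[
a_f=\rho_l(f)\otimes1-1\otimes\lambda_{l+1}(f)\ \in\ \sC(U\times U).
\]
Direct calculation gives
\begin{equation}\label{leibniz}
a_{fg}=a_g\star(\rho_l(f)\otimes1)+a_f\star(1\otimes\lambda_{l+1}(g)),\qquad [a_f,a_g]=-a_{[f,g]}.
\end{equation}

\begin{lemma}\label{generate}
Let $Z^1,\dots,Z^n\in\sA_l(U)$ lift holomorphic coordinates $z^1,\dots,z^n$. Then every $a_f$ belongs to the right ideal generated by $a_{Z^1},\dots,a_{Z^n}$.
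\end{lemma}

\begin{proof}
Write $a^b=a_{Z^b}$, with symbol $s^b=z^b(x)-z^b(y)$. At a point of the diagonal, let $\hat\sC$ be the star algebra of Taylor series, with the topology of coefficientwise convergence, and let $\hat\sI=\sum a^b\star\hat\sC$. This ideal is closed, being the image of a continuous linear map between linearly compact spaces. By \eqref{leibniz} it contains $a_f$ whenever $f$ is a polynomial in the $Z^b$ over $\CC[[\hbar]]$. Such polynomials are dense in the Taylor series of $\sA_l$, and $f\mapsto a_f$ is continuous because $\rho_l$ and $\lambda_{l+1}$ are differential. So $\hat\sI$ contains every $a_f$.

Next we check that $\hat\sI\cap\hbar\hat\sC=\hbar\hat\sI$. Suppose that $u=\sum a^b\star c_b$ is divisible by $\hbar$. The $s^b$ form a regular sequence, so $c_b=\sum_d s^de_{db}$ modulo $\hbar$, with $e$ skew. Then $u=\frac12\sum[a^b,a^d]\star e_{db}$ modulo $\hbar\hat\sI$, and $[a^b,a^d]\in\hbar\hat\sI$ by \eqref{leibniz}.

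Now let $u\in\sC(U\times U)$ have its Taylor series in $\hat\sI$ at every point of the diagonal. The expansion of $u_0$ in $(s,\bar s)$ along the diagonal then has no terms free of $s$. By Borel's lemma, $u_0$ is a combination of the $s^b$ plus a function $r$ which is flat along the diagonal. Since $r=\sum s^b(\bar s^br/|s|^2)$, we get $u_0=\sum s^bc_b$ with $c_b$ smooth. By the preceding paragraph, $\hbar^{-1}(u-\sum a^b\star c_b)$ satisfies the same hypothesis as $u$. Iteration completes the proof.
\end{proof}

We obtain a sheaf of right ideals $\sI_l$ on $M\times M$. It is generated by the $a_{Z^b}$ on each $U\times U$, and equals $\sC$ away from the diagonal. For $i<j$, let $\sI_{ij}$ be the sheaf of right ideals on $M^{j-i}$ generated by the pullbacks of the $\sI_l$ with $i<l<j$.

\begin{definition}
A sequence $R$ of linear maps from $\cH_{i+1}\otimes\dots\otimes\cH_j$ to Hilbert spaces, with norms bounded by a power of $k$, is \emph{balanced} if $RT_u\equiv0$ for every global section $u$ of $\sI_{ij}$.
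\end{definition}

This is the precise form of the rule $R(\psi f\otimes\psi')=R(\psi\otimes f\psi')$ for $f\in\sA_l$. The tensor product over the sheaves $\sA_l$ should be the universal balanced map, which we now construct.

\section{Ground states of positive ideals}\label{ground}

In this section $(Y,\Omega)$ is any compact prequantized symplectic manifold, and $\Delta\subset Y$ is a compact connected submanifold of codimension $2d>0$.

\begin{definition}\label{positive}
A sheaf of left ideals $\sJ\subset\sC$ is \emph{positive along $\Delta$} if it equals $\sC$ away from $\Delta$, and if near each point of $\Delta$ it has generators $b_1,\dots,b_d$ with the following properties.
\begin{enumerate}
\item Their symbols define a submersion $s=(s_1,\dots,s_d)$ to $\CC^d$ with zero set $\Delta$.
\item $[b_a,b_c]\in\hbar\sJ$.
\item The matrix $\ell_{ac}=\ii\{s_a,\bar s_c\}$ is positive definite on $\Delta$.
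\end{enumerate}
\end{definition}

The Leibniz rule gives $[\sJ,\sJ]\subset\hbar\sJ$. The symbols of global sections of $\sJ$ form an ideal $J_0\subset C^\infty(Y)$ which is closed under the Poisson bracket. By (2) and (3), $\Delta$ is symplectic, and its normal bundle has a compatible complex structure in which the $d\bar s_a$ are complex linear.

Choose finitely many global sections which generate $\sJ$ at every point. Denote their symbols by $\beta=(\beta_1,\dots,\beta_m)$ and their Toeplitz operators by $B=(B_1,\dots,B_m):\cH\to\cH\otimes\CC^m$. The \emph{ground projection} $P$ is the spectral projection of $\Box=B^*B$ for the interval $[0,k^{-2}]$.

\begin{theorem}\label{gs}
Let $\sJ$ be positive along $\Delta$, and let $\cG=P\cH$.
\begin{enumerate}
\item We have $T_uP\equiv0$ for all $u\in\sJ(Y)$, and $\|(1-P)\psi\|\le Ck^{1/2}\|B\psi\|$ for all $\psi\in\cH$.
\item $\dim\cG=\int_\Delta e^{k\Omega/2\pi}\Td(\Delta)$.
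\item There is a unital, positivity preserving linear map $S:C^\infty(\Delta)\to\End\cG$ with
\begin{equation}\label{calculus}
S_fS_g=S_{fg}+O(k^{-1}),\qquad [S_f,S_g]=\tfrac\ii kS_{\{f,g\}}+O(k^{-2}),\qquad \|S_f\|\to\sup|f|,
\end{equation}
where the bracket is that of $\Omega|_\Delta$. If $u\in C^\infty(Y)$ restricts to $f$, then $PT_uP=S_f+O(k^{-1})$ and $T_uP=S_fP+O(k^{-1/2})$.
\end{enumerate}
\end{theorem}

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem~\ref{gs}(1)]
By a partition of unity, each $u\in\sJ(Y)$ is a left combination of the generators. Hence
\begin{equation}\label{dominate}
\|T_u\psi\|\le C\|B\psi\|+O(k^{-\infty})\|\psi\|.
\end{equation}
Let $\psi$ be a unit vector and put $\Psi=B\psi$. Commuting $B_\alpha$ past $B_\gamma^*$ in $\|\Box\psi\|^2=\sum\ip{B_\alpha B_\gamma^*B_\gamma\psi}{B_\alpha\psi}$, we obtain the identity
\begin{equation}\label{bochner}
\|\Box\psi\|^2=\ip{\Box\Psi}{\Psi}-\tfrac12\sum_{\alpha,\gamma}\|[B_\alpha,B_\gamma]\psi\|^2+\sum_{\alpha,\gamma}\ip{[B_\alpha,B_\gamma^*]\Psi_\gamma}{\Psi_\alpha},
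\end{equation}
where $\Box$ acts on each component of $\Psi$. Since $[\sJ,\sJ]\subset\hbar\sJ$, the first sum is $O(k^{-2})\|\Psi\|^2+O(k^{-\infty})$ by \eqref{dominate}. The second sum is
\[
k^{-1}\ip{T_\Lambda\Psi}{\Psi}+O(k^{-2})\|\Psi\|^2,\qquad\text{where }\Lambda_{\alpha\gamma}=\ii\{\beta_\alpha,\bar\beta_\gamma\}.
\]

The matrix $\Lambda$ need not be invertible, because the generators may be redundant. Let $\mathbf b$ be the column of global generators and $b$ a column of local generators as in Definition~\ref{positive}. Locally we can write $\mathbf b=G\star b$ and $b=H\star\mathbf b$. On $\Delta$ we then have $H_0G_0=1$ and $\Lambda=G_0\ell G_0^*$. So the image of $\Lambda|_\Delta$ is a subbundle $E\subset\Delta\times\CC^m$ of rank $d$, equal to the image of $G_0$, and $\Lambda$ is positive definite on $E$.

Use a partition of unity to patch the matrices $G\star H$ near $\Delta$ with the identity matrix away from $\Delta$. This gives a global matrix $U$ such that $U\star\mathbf b=\mathbf b$ and $U_0|_\Delta$ takes values in $E$. Choose $c>0$ with $\Lambda\ge2c$ on $E$. By compactness, for some constant $C$,
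\[
U_0^*(\Lambda-2c)U_0+c+C|\beta|^2\ge0\quad\text{on }Y.
\]
Now $T_U\Psi=\Psi+O(k^{-\infty})$ and $T_{|\beta|^2}=\Box+O(k^{-1})$. Positivity of Toeplitz operators therefore gives
\[
\ip{T_\Lambda\Psi}{\Psi}\ge\big(c-O(k^{-1})\big)\|\Psi\|^2-C\ip{\Box\Psi}{\Psi}-O(k^{-\infty}).
\]
Insert this in \eqref{bochner}. For $k>C$ the term $-Ck^{-1}\ip{\Box\Psi}{\Psi}$ is absorbed, and we find
\[
\Box^2\ge\frac c{2k}\,\Box-O(k^{-\infty}).
\]
Thus every eigenvalue of $\Box$ is either $O(k^{-\infty})$, uniformly, or at least $c/4k$. Together with \eqref{dominate}, this proves (1).
\end{proof}

It follows that $T_uP=O(k^{-1})$ for $u\in J_0$. Any function $u$ vanishing on $\Delta$ can be written as $u'+u''$ with $u'\in J_0$ and $u''\in\bar J_0$. Applying this to $u$ and to $|u|^2$ gives
\begin{equation}\label{vanish}
PT_uP=O(k^{-1}),\qquad T_uP=O(k^{-1/2})\qquad\text{if }u|_\Delta=0.
\end{equation}

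\subsection{The number of ground states}

\begin{proof}[Proof of Theorem~\ref{gs}(2)]
Step 1: a Koszul operator. Extend $E$ to a subbundle of $V\times\CC^m$ over a tubular neighbourhood $V$ of $\Delta$, and let $t$ be the orthogonal projection of $\beta$ to $E$. After shrinking $V$, the components $t_a$ of $t$ in any local unitary frame generate $J_0$ locally. Near $\Delta$ they are obtained from the $s_a$ by an invertible matrix.

The endomorphism $\sD=t\wedge{}+(t\wedge{})^*$ of $\bigwedge E$ is odd and self-adjoint, and has square $|t|^2$. By the clutching construction, there is a graded Hermitian bundle $W=W^+\oplus W^-$ on $Y$ with an odd self-adjoint endomorphism, again denoted $\sD$, with two properties. It is invertible away from $\Delta$. Over a smaller $V$, it is the orthogonal sum of $(\bigwedge E,\sD)$ and a bundle on which $\sD$ is invertible. The class $W^+-W^-$ is the $K$-theoretic pushforward of the trivial line bundle on $\Delta$, for the complex structure on the normal bundle described above.

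Embed $W^\pm$ isometrically in trivial bundles, with projections $p^\pm$. Put $p=p^+\oplus p^-$ and extend $\sD$ by zero to a matrix function. Let $\cH^\pm$ be the spectral subspaces of $T_{p^\pm}$ given by Lemma~\ref{rank}, and let $D$ be the compression of $T_\sD$ to $\cH^+\oplus\cH^-$. On that space, $D=T_\sD+O(k^{-1})$. The Riemann--Roch theorem for embeddings \cite{AH} gives
\begin{equation}\label{index}
\dim\cH^+-\dim\cH^-=\int_\Delta e^{k\Omega/2\pi}\Td(\Delta).
\end{equation}
Choose a real function $\chi_V\in C_c^\infty(V)$ equal to $1$ near $\Delta$, and let $w$ be the section $\chi_V\cdot1$ of $\bigwedge^0E\subset W^+$.

Step 2: approximate zero modes. Suppose that, along a subsequence of levels, $\Psi\in\cH^+\oplus\cH^-$ are unit vectors with $\|D\Psi\|=o(k^{-1/2})$. We claim that $\psi=T_w^*\Psi$ satisfies
\begin{equation}\label{claim}
\|\psi\|\to1,\qquad \|B\psi\|=o(k^{-1/2}).
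\end{equation}
Let $h$ be a Hermitian matrix function whose quadratic form is nonnegative on $\bigwedge E|_\Delta$. For each $\epsilon>0$ there is a constant $C$ such that $h+\epsilon+C(\sD^2+1-p)\ge0$ on $Y$. It follows that
\begin{equation}\label{liminf}
\liminf\ip{T_h\Psi}{\Psi}\ge0.
\end{equation}

Write $\chi_V$ as a finite sum of real functions $\chi$, each supported in a set where $E$ has a unitary frame. For one such $\chi$, let $\kappa$ be the orthogonal projection onto $\bigwedge E\cong\bigwedge\CC^d$, and put $\Phi_\chi=T_{\chi\kappa}\Psi$. Extend the $t_a$ from a neighbourhood of $\operatorname{supp}\chi$ to all of $Y$. Put $\sD_0=\sum(t_a\theta_a+\bar t_a\theta_a^*)$, where the $\theta_a$ are the exterior multiplications on $\bigwedge\CC^d$. Since $\sD_0\chi\kappa=\chi\kappa\sD$, we have $\|T_{\sD_0}\Phi_\chi\|=o(k^{-1/2})$. On the other hand,
\[
T_{\sD_0}^2=\sum_aT_{t_a}^*T_{t_a}+k^{-1}T_\Theta+O(k^{-2}),
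\]
where $\Theta$ is Hermitian. On $\Delta\cap\operatorname{supp}\chi$ the brackets $\{t_a,t_c\}$ vanish, so there
\[
\Theta=\sum\ii\{t_a,\bar t_c\}\,\theta_a\theta_c^*\ \ge\ c\,(1-\varpi),
\]
where $c>0$ and $\varpi$ is the projection onto degree zero. Applying \eqref{liminf} to $h=\chi^2\kappa^*(\Theta-c(1-\varpi))\kappa$, we obtain
\[
k\sum_a\|T_{t_a}\Phi_\chi\|^2+c\,\|(1-\varpi)\Phi_\chi\|^2\longrightarrow0.
\]
Now $\psi=\sum_\chi\varpi\Phi_\chi$, and near $\operatorname{supp}\chi$ each $\beta_\alpha$ is a combination of the $t_a$. This gives $\|B\psi\|=o(k^{-1/2})$. The functions $1-ww^*$ and $\sum_\chi\chi\kappa^*(1-\varpi)\kappa$ agree on $\bigwedge E|_\Delta$, and the expectation in $\Psi$ of the Toeplitz operator of the second tends to zero. Applying \eqref{liminf} to their difference, with both signs, gives $\|\psi\|\to1$. This proves \eqref{claim}.

Step 3: comparison. Since $T_w^*$ vanishes on $\cH^-$, \eqref{claim} implies that $\|D\Psi\|\ge ck^{-1/2}\|\Psi\|$ on $\cH^-$ for some $c>0$. So $D:\cH^+\to\cH^-$ is surjective, its nonzero singular values are at least $ck^{-1/2}$, and its kernel $\mathcal K$ has dimension \eqref{index}. By \eqref{claim} and part (1), the map $PT_w^*:\mathcal K\to\cG$ is injective.

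Conversely, let $\psi\in\cG$ be a unit vector. Then $T_w\psi$ lies within $O(k^{-1})$ of $\cH^+$, and its norm tends to $1$ by \eqref{vanish}. The components of $\sD w=\chi_Vt$ belong to $J_0$, so $T_\sD T_w\psi=O(k^{-1})$. Hence $T_w\psi$ lies within $O(k^{-1/2})$ of $\mathcal K$, and $\cG$ injects into $\mathcal K$.
\end{proof}

\subsection{The induced Toeplitz calculus}

\begin{proof}[Proof of Theorem~\ref{gs}(3)]
Choose a tubular retraction $\varrho:V\to\Delta$ whose fibres meet $\Delta$ symplectically orthogonally, a cutoff function $0\le\chi\le1$ supported in $V$ and equal to $1$ near $\Delta$, and a point $x_0\in\Delta$. Define
\[
\tilde f=\chi\,f\circ\varrho+(1-\chi)f(x_0),\qquad S_f=PT_{\tilde f}P.
\]
Along $\Delta$, the Hamiltonian vector field of $\tilde f$ is tangent to $\Delta$ and equals that of $f$. In particular $\{\beta,\tilde f\}$ vanishes on $\Delta$, so by \eqref{vanish},
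\[
BT_{\tilde f}P\equiv[B,T_{\tilde f}]P=\tfrac\ii kT_{\{\beta,\tilde f\}}P+O(k^{-2})=O(k^{-3/2}).
\]
Part (1) now gives $(1-P)T_{\tilde f}P=O(k^{-1})$, and hence $S_fS_g=PT_{\tilde f}T_{\tilde g}P+O(k^{-2})$. With \eqref{vanish}, this proves every assertion except the one about norms.

Clearly $\|S_f\|\le\sup|f|$. Any subsequential limit of the normalized traces $f\mapsto\operatorname{Tr}S_f/\dim\cG$ is a probability measure on $\Delta$. It vanishes on Poisson brackets, by the commutator formula. So it is invariant under Hamiltonian flows, and must be the normalized Liouville measure. Taking traces of powers of $S_f^*S_f$, we see that $\liminf\|S_f\|$ is at least the $L^{2q}$ norm of $f$ for every $q\in\mathbb N$.
\end{proof}

\section{The noncommutative coordinate ring}\label{ring}

We can now state the main result. For a chain, we write $\pi_l$ for the bivector of $F_l$ and $\partial_l$ for the Dolbeault operator of $X_l$.

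\begin{theorem}\label{main}
Let $F_1,\dots,F_N$ be a positive chain of prequantized GK structures on $M$, with $H^2(X_l,\cO)=0$ for all $l$, and quantize the $X_l$ as in Section~\ref{morita}. For large $k$ and $i<j$ there are subspaces
\[
\cH_{ij}\subset\cH_{i+1}\otimes\dots\otimes\cH_j,\qquad\cH_{l-1,l}=\cH_l,
\]
with orthogonal projections $P_{ij}$, which have the following properties.
\begin{enumerate}
\item The map $P_{ij}$ is balanced, and every balanced map $R$ satisfies $R\equiv RP_{ij}$. This determines $P_{ij}$ up to $O(k^{-\infty})$.
\item The space $\cH_{ij}$ quantizes the composite $F_{ij}$. That is,
\[
\dim\cH_{ij}=\int_Me^{kF_{ij}/2\pi}\Td(X_i),
\]
and there are operators $S_f\in\End\cH_{ij}$, for $f\in C^\infty(M)$, satisfying \eqref{calculus} for the Poisson bracket of $F_{ij}$.
\item The products $m_{ilj}:\cH_{il}\otimes\cH_{lj}\to\cH_{ij}$ obtained by restricting $P_{ij}$ satisfy
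\[
m_{ilj}m_{ilj}^*\equiv1,\qquad m_{ilj}(S_f\otimes S_g)=S_{fg}\,m_{ilj}+O(k^{-1/2}).
\]
In particular they are surjective. They are associative to all orders: for $i<l<l'<j$,
\[
m_{il'j}(m_{ill'}\otimes1)\equiv m_{ilj}(1\otimes m_{ll'j}).
\]
\item For $0<l<N$ and $u\in C^\infty(M)$, put $R_u=m_{l-1,l,l+1}(T_u\otimes1-1\otimes T_u)$. Then
\[
k\,R_uR_u^*=S_{q(u)}+O(k^{-1/2}),\qquad q(u)=-\ii(\pi_l+\pi_{l+1})(\partial_l\bar u,\bar\partial_lu).
\]
The function $q(u)$ is nonnegative, and vanishes exactly where $\bar\partial_lu=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $j=i+1$ take $P_{ij}=1$ and $S=T$. For $j>i+1$, we first check that the left ideal $\sJ_{ij}=\overline{\sI_{ij}}$ is positive along the diagonal of $M^{j-i}$. It equals $\sC$ away from the diagonal. Near the diagonal it is generated by the conjugates of the elements $a_{Z^b}$ attached to the junctions $i<l<j$. Their symbols define a submersion whose zero set is the diagonal.

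Two generators of $\sI_{ij}$ at the same junction have commutator in $\hbar\sI_{ij}$, by \eqref{leibniz} and Lemma~\ref{generate}. Generators at different junctions commute, since the images of $\lambda_l$ and $\rho_l$ commute. The differentials of the symbols of $\sI_{ij}$ span the bundle $\cN$ of Lemma~\ref{levi}, and that lemma gives condition (3) of Definition~\ref{positive}.

Choose global generators for each $\overline{\sI_l}$, use their pullbacks to generate $\sJ_{ij}$, and let $P_{ij}$ be the ground projection. Statement (1) is the adjoint of Theorem~\ref{gs}(1). Statement (2) follows from parts (2) and (3) of that theorem, since $\Omega$ restricts to $F_{ij}$ on the diagonal and $F_{ij}$ tames $I_i$.

The generators of $\sJ_{il}$ and $\sJ_{lj}$ are among those of $\sJ_{ij}$, so they annihilate $P_{ij}$ up to $O(k^{-\infty})$. The inequality in Theorem~\ref{gs}(1), applied to these two ideals, gives
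\[
P_{ij}(P_{il}\otimes P_{lj})\equiv P_{ij}.
\]
It follows that $m_{ilj}m_{ilj}^*\equiv1$. It also follows that both sides of the associativity law agree with the restriction of $P_{ij}$ up to $O(k^{-\infty})$. Moreover, on $\cH_{il}\otimes\cH_{lj}$ we have
\[
m_{ilj}(S_f\otimes S_g)\equiv P_{ij}T_{\tilde f\otimes\tilde g}=S_{fg}P_{ij}+O(k^{-1/2}),
\]
by Theorem~\ref{gs}(3). This proves (3).

For (4), put $P=P_{l-1,l+1}$ and $v=\bar u(x)-\bar u(y)$, so that $R_uR_u^*=PT_v^*T_vP$. Write $v=v'+v''$ with $v'\in J_0$ and $v''\in\bar J_0$. Along the diagonal, $dv''=(\partial_l\bar u,-\partial_l\bar u)$. The operators $T_{v'}P$ and $T_{v''}^*P$ are $O(k^{-1})$, and $T_{v''}P=O(k^{-1/2})$. Therefore
\[
R_uR_u^*=P[T_{v''}^*,T_{v''}]P+O(k^{-3/2})=\tfrac\ii k\,PT_{\{\overline{v''},v''\}}P+O(k^{-3/2}).
\]
On the diagonal, $\ii\{\overline{v''},v''\}=q(u)$. The last assertion is Lemma~\ref{brackets}(3).
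\end{proof}

The Toeplitz operators determine the forms $F_l$. By (4), the products then determine the complex structures $I_l$ for $0<l<N$. For $N\ge3$ they therefore determine $Q=(I_1-I_2)F_2^{-1}$, together with the GK metric of every inner link of the chain. In the K\"ahler case all products are taken over the same complex structure, and $Q$ measures the failure of this.

\subsection{Examples}

\begin{corollary}
Let $X$ be a projective manifold with $H^2(X,\cO)=0$, let $L$ be an ample line bundle, and let $\sigma$ be any holomorphic Poisson structure. There is $t_0>0$ such that, for every $N$ and every $0<t\le t_0/N$, Theorem~\ref{main} applies to a chain of length $N$ starting at $(X,t\sigma)$, and
\[
\dim\cH_{ij}=\dim H^0(X,L^{k(j-i)}).
\]
\end{corollary}

\begin{proof}
In Example~\ref{hitchin}, take $[\omega]=2\pi c_1(L)$ and put $F_l=t^{-1}(G_{lt}-G_{(l-1)t})$. This is a positive chain for the bivector $tQ$, and each $F_l$ is prequantized by a connection on $L$. For $t_0$ small, $H^2(X_l,\cO)=0$ by semicontinuity. The dimension formula follows from Riemann--Roch and Serre vanishing.
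\end{proof}

\begin{example}
The corollary applies to every Poisson structure on $\mathbb{CP}^n$, including the elliptic structures of Sklyanin and Feigin--Odesskii, which have no torus symmetry. With $L=\cO(1)$, the space $\cH_{ij}$ has dimension $\binom{k(j-i)+n}{n}$. The parameter $t$ stays fixed as $k\to\infty$, so each product is taken over a complex structure $I_l$ which does not approach the original one.
\end{example}

\begin{example}\label{every}
Let $(I_+,I_-,Q,F)$ be any GK structure for which $[F]/2\pi$ is rational and $X_\pm$ are K\"ahler with $H^2(\cO)=0$. We do not assume that it is a small deformation of a K\"ahler structure. Apply Example~\ref{hitchin} on both $X_+$ and $X_-$, with K\"ahler classes in $2\pi H^2(M,\mathbb Q)$, to obtain families $G^\pm_t$. For small rational $t>0$, the sequence $(-G^+_{-t},\,F,\,G^-_t)$ is a positive chain. After multiplying the forms by an integer and dividing $Q$ by it, we may apply Theorem~\ref{main}. Thus, up to scale, every such GK structure is recovered from an asymptotically associative product.
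\end{example}

\section{Generalized K\"ahler geometry from associativity}\label{conv}

We finish by showing that the geometry used above is the only possible one. Let $F_1,F_2,F_3$ be arbitrary prequantized symplectic forms on $M$. For $l=1,2$, let $\sJ_l$ be any ideal on $(M\times M,F_l\oplus F_{l+1})$ which is positive along the diagonal. By Theorem~\ref{gs}, its ground projection
\[
P_l:\cH_l\otimes\cH_{l+1}\to\cG_l
\]
is a product with values in a quantization of $F_l+F_{l+1}$. Along the diagonal, the differentials of the symbols of $\overline{\sJ_l}$ are the covectors $(\xi,-\xi)$ with $\xi$ in a subbundle $\Lambda_l\subset T^*M\otimes\CC$, and $\Lambda_l\oplus\bar\Lambda_l=T^*M\otimes\CC$. So the product determines an \emph{almost} complex structure $I_l$, whose $(1,0)$-forms are $\Lambda_l$.

\begin{theorem}\label{converse}
Assume that $F_1+F_2+F_3$ is nondegenerate. Suppose that there are Hilbert spaces $\cG$ and uniformly bounded maps $m':\cG_1\otimes\cH_3\to\cG$ and $m'':\cH_1\otimes\cG_2\to\cG$ satisfying the associativity law
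\[
\mu:=m'(P_1\otimes1)\equiv m''(1\otimes P_2).
\]
Suppose also that $\mu$ vanishes nowhere, in the sense that $\|\mu T_u\|\to0$ only if $u\in C^\infty(M^3)$ vanishes on the diagonal. Then $I_1$ and $I_2$ are integrable, and $(I_1,I_2,Q,F_2)$ is a degenerate GK structure of symplectic type, where $Q=(I_1-I_2)F_2^{-1}$. If $F_2$ tames $I_1$, it is a GK structure.
\end{theorem}

The products of Theorem~\ref{main} satisfy these hypotheses. No cohomological assumption is needed in this direction.

\begin{proof}
Let $\mathfrak a$ be the set of $u\in\sC(M^3)$ with $\mu T_u\equiv0$. It is a right ideal, and it is closed under $(u,v)\mapsto\hbar^{-1}[u,v]$. By associativity and Theorem~\ref{gs}(1), it contains the pullbacks of the global sections of both $\overline{\sJ_1}$ and $\overline{\sJ_2}$. Its symbols therefore form an ideal $\mathfrak a_0$ which is closed under the Poisson bracket. They vanish on the diagonal $\Delta$, because $\mu$ vanishes nowhere.

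At each point of $\Delta$, the differentials of $\mathfrak a_0$ thus form an isotropic subspace of the complexified conormal space. That space is symplectic of dimension $4n$, since $F_1+F_2+F_3$ is nondegenerate. The subspace contains
\[
\cN=\{(\xi,\ \zeta-\xi,\ -\zeta)\ :\ \xi\in\Lambda_1,\ \zeta\in\Lambda_2\},
\]
which has dimension $2n$, and so it equals $\cN$. Isotropy gives $\pi_2(\Lambda_1,\Lambda_2)=0$. Hence $F_2^{-1}\Lambda_2$ is the $(0,1)$-tangent bundle of $I_1$, which is equivalent to $F_2I_1+I_2^*F_2=0$.

To prove integrability, let $s'(y,z)$ be a symbol of $\overline{\sJ_2}$, and define a complex vector field on $M$ by
\[
v(y)=F_2^{-1}(d_ys')(y,y).
\]
These vector fields span the $(0,1)$-tangent bundle of $I_1$. Let $s(x,y)$ be a symbol of $\overline{\sJ_1}$, and let $v$ act in the variable $y$. Then
\[
(vs)(x,y)=\{s',s\}(x,y,y).
\]
Since $\{s',s\}\in\mathfrak a_0$, its differential along $\Delta$ lies in $\cN$. So the differential of $vs$ along the diagonal of $M\times M$ has the form $(\xi,-\xi)$ with $\xi\in\Lambda_1$. If $\tilde v$ is another vector field of the same kind, it follows that $\tilde v(vs)$ vanishes on the diagonal, and likewise $v(\tilde vs)$. Thus $[v,\tilde v]$ is annihilated by $\Lambda_1$, and $I_1$ is integrable by the Newlander--Nirenberg theorem. Exchanging the first and third factors shows that $I_2$ is integrable.

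Finally, the sheaves of holomorphic functions of $I_1$ and $I_2$ are each other's commutants for the bracket of $F_2$. By the Jacobi identity each is closed under that bracket, and so carries a holomorphic Poisson structure. The calculation in Lemma~\ref{brackets} shows that $Q=I_1F_2^{-1}+F_2^{-1}I_1^*$ is skew, and identifies these Poisson structures with $\sigma_+$ and $-\sigma_-$. So $(I_1,I_2,Q,F_2)$ satisfies all the conditions of Section~\ref{chains}.
\end{proof}

\end{document}
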